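\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Persistent resonances and their spectral applications]{Persistent resonances and the failure of localization for smooth quasi-periodic Schr\"odinger operators}
\author{Claude}
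\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Diophantine frequency and a positive Lyapunov exponent do not force localization when the potential is only smooth. For every Diophantine frequency we construct a $C^\infty$ Morse function, arbitrarily close to $\cos4\pi x$, and a sequence of couplings tending to infinity, such that the Schr\"odinger operator has singular continuous spectrum for almost every phase, at energies where the Lyapunov exponent is large. At the first of these couplings, the singular continuous part carries all but a small fraction of the density of states. Thus the theorem of Sinai and Fr\"ohlich--Spencer--Wittwer does not extend from one well to two, and the sharp arithmetic transition is not universal in the smooth category. The proof keeps two eigenvalue branches in exact resonance at infinitely many scales.
\end{abstract}

\maketitle

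\section{Introduction}
We study the quasi-periodic Schr\"odinger operator on $\ell^2(\Z)$
\begin{equation}\label{op}
(H_{\lambda V,\alpha,x}u)_j=u_{j+1}+u_{j-1}+\lambda V(x+j\alpha)u_j,
\end{equation}
with phase $x\in\T=\R/\Z$, coupling $\lambda>0$ and potential $V\in C^\infty(\T,\R)$. The frequency $\alpha$ is always \emph{Diophantine}: $\|j\alpha\|_\T\geqslant c|j|^{-A}$ for some $c,A>0$ and all $j\neq0$, where $\|\cdot\|_\T$ is the distance to $\Z$. We write $L_{\lambda V}(E)$ for the Lyapunov exponent and $\cN_{\lambda V}$ for the density of states measure.

A basic question is how much of the analytic theory of \eqref{op} survives for smooth potentials. At small coupling the answer is that most of it does. Cai and Ge \cite{CG} extended Eliasson's reducibility theorem \cite{E92} to the $C^k$ class, and deduced generic Cantor spectrum, as well as pure point spectrum for the dual operator. This paper concerns large coupling, where the answer turns out to be different.

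\subsection{Singular continuous spectrum}
For Diophantine $\alpha$ and large $\lambda$ one expects Anderson localization, that is, pure point spectrum with exponentially decaying eigenfunctions, for almost every phase. Jitomirskaya \cite{J} proved this for $V=\cos2\pi x$ and all $\lambda>2$. Sinai \cite{Sinai} and Fr\"ohlich, Spencer and Wittwer \cite{FSW} proved it at large coupling for $C^2$ Morse functions with two critical points; see \cite{FV} for the asymmetric case. Eliasson \cite{E97} obtained pure point spectrum for Gevrey potentials which are non-degenerate and transversal to their own translates. Recently Cao, Shi and Zhang \cite{CSZ} proved localization at large coupling for every non-constant analytic potential.

These results suggest that localization should hold at large coupling for every smooth Morse function. We show that it does not.

\begin{Theorem}\label{main}
Let $\alpha$ be Diophantine and let $\lambda_0$ be sufficiently large. There exist $V\in C^\infty(\T,\R)$, couplings $\lambda_0<\lambda_1<\cdots\to\infty$, and compact subsets $\Sigma_k$ of the spectrum of $H_{\lambda_kV,\alpha,x}$, of positive Lebesgue measure, such that for every $k\geqslant0$:
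\begin{enumerate}
\item $L_{\lambda_kV}(E)\geqslant\big(1-2(\log\lambda_0)^{-1/6}\big)\log\lambda_k$ for all $E\in\Sigma_k$;
\item for every $x\in\T$, the spectral measures of $H_{\lambda_kV,\alpha,x}$ have no atoms and no absolutely continuous part on $\Sigma_k$;
\item $\cN_{\lambda_kV}(\Sigma_k)>0$.
\end{enumerate}
In particular, $H_{\lambda_kV,\alpha,x}$ has non-empty singular continuous spectrum for all $k$ and almost every $x$. Moreover, as $\lambda_0\to\infty$,
$$
V\to\cos4\pi x\ \text{ in } C^\infty(\T),\qquad \cN_{\lambda_0V}(\Sigma_0)\to1 .
$$
\end{Theorem}

\begin{Remark}
The function $V$ is a Morse function with four critical points. The limit $\cos4\pi x$ gives the almost Mathieu operator with the Diophantine frequency $2\alpha$, which is localized for almost every phase. So neither the bound on the number of critical points in \cite{Sinai,FSW,FV} nor the analyticity in \cite{CSZ} can be dropped.
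\end{Remark}

\begin{Remark}
We make no claim about the Lyapunov exponent or the spectral type outside $\Sigma_k$, nor about couplings other than the $\lambda_k$.
\end{Remark}

Singular continuous spectrum with positive Lyapunov exponent was known to arise from Liouville frequencies \cite{AS}, from exceptional phases of even potentials \cite{JS}, and from generic continuous potentials \cite{BD}. In each case the sequence $V(x+j\alpha)$ has very accurate repetitions or reflections. To our knowledge, Theorem \ref{main} is the first example with a smooth potential, a Diophantine frequency and typical phases. In the opposite direction, localization is known when the frequency is allowed to vary \cite{BG,Klein}, and at large coupling for most potentials in suitable random families \cite{Chan,CS}.

\subsection{The arithmetic transition}
Let $\beta(\alpha)=\limsup_{n} q_n^{-1}\log q_{n+1}$, where $q_n$ are the continued fraction denominators of $\alpha$. For the almost Mathieu operator and almost every phase, the spectrum is singular continuous where $0<L<\beta(\alpha)$ and pure point where $L>\beta(\alpha)$ \cite{AYZ,JL}. This transition has been conjectured to be universal for one-frequency operators; see the account in \cite{JLS}. It has been established for analytic potentials at energies of acceleration one \cite{GJ,Han}, and for monotone potentials, even with flat pieces \cite{JK,JLS}. Since $\beta(\alpha)=0$ for Diophantine $\alpha$, we obtain the following.

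\begin{Corollary}
Universality fails for $C^\infty$ potentials. For every Diophantine $\alpha$ there is a smooth Morse potential for which the region $\{E:L(E)>\beta(\alpha)\}$ carries singular continuous spectrum for almost every phase.
\end{Corollary}

Our result does not address the conjecture for analytic potentials.

\subsection{Persistent resonances}
Localization proofs work by excluding double resonances. We construct a potential for which they occur at every scale, on a set of energies of positive measure.

\begin{Theorem}\label{res}
For the potential of Theorem \ref{main} there are $c>0$ and scales $Z_{n+1}=\exp(Z_n^2)$ with the following property. For every $E\in\Sigma_k$ and $n\geqslant k$ there exist a phase $y$, an integer $N\in[Z_{n+1},2Z_{n+1}]$, and two unit vectors, supported within distance $\sqrt{Z_{n+1}}$ of the sites $0$ and $N$ respectively, each satisfying
$$
\|(H_{\lambda_kV,\alpha,y}-E)\psi\|\leqslant\lambda_ke^{-cZ_n^3},\qquad\|\psi\|_\infty\leqslant0.9^{\,n-k}.
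$$
\end{Theorem}

The idea is as follows. Put $f(x)=\cos4\pi x$. Its two falling branches are translates of each other, and so are its two rising branches. Suppose that for phases $y$ in an interval there are two states, located at $0$ and $N$, both with energy $f(y)$ after dividing by $\lambda$. They hybridize, and the common energy splits by an exponentially small amount which depends on $y$. We correct the potential so that the two new energies are exactly $f(y-t)$ and $f(y+t)$, where $t$ is locally constant and $2t\equiv(N-N')\alpha$ for some much larger integer $N'$. The two new branches are then again translates of each other along the orbit, now at distance $N'$, and the procedure can be repeated. Each repetition spreads every state further, so no eigenfunction survives.

The main difficulty is that a correction at one site moves all the states living there. We therefore have to invert the matrix of squared amplitudes of these states. For this reason we mix them with weights $\frac34$ and $\frac14$; equal weights would make the matrix singular.

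Several ingredients have antecedents. Elimination of non-resonant sites by Schur complements is standard in multi-scale analysis \cite{FSW,Bou,CSZ}. Adjusting a potential in order to prescribe eigenvalues goes back to Craig \cite{Craig} and P\"oschel \cite{Poschel}. Infinitely many resonances were used by Eliasson \cite{E02} to produce ergodic $SO(3,\R)$ cocycles. Wang and You \cite{WY} modified smooth cocycles scale by scale to make the Lyapunov exponent discontinuous.

\subsection{Structure of this paper}
Section 2 collects notation and standard facts. Section 3 contains the inductive construction, which ends with Theorem \ref{limit}, a detailed version of Theorem \ref{res}. In Section 4 we derive the spectral consequences and prove Theorem \ref{main}.

\section{Preliminaries}
From now on we divide \eqref{op} by $\lambda$, put $\e=1/\lambda$, and work with
$$
(H_xu)(j)=\e\big(u(j+1)+u(j-1)\big)+V(x+j\alpha)u(j).
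$$
Energies are rescaled accordingly. We call $\e$ the \emph{hopping}. The standard basis of $\ell^2(\Z)$ is $(e_j)$. The constants $C,c>0$ depend only on $\alpha$.

\subsection{Lyapunov exponent and density of states}\label{facts}
Let $A_m(x)$ be the transfer matrix of $H_xu=Eu$ across the sites $1,\dots,m$. We use three facts; see \cite{DF} for background.
\begin{enumerate}
\item[(F1)] $\frac1m\log\sup_x\|A_m(x)\|\to L(E)$ for every $E$ \cite{Furman}.
\item[(F2)] For every $x$, the absolutely continuous parts of the spectral measures of $H_x$ vanish on $\{L>0\}$. This is the Ishii--Pastur theorem combined with the result of Last and Simon \cite{LS} that the essential support of the absolutely continuous spectrum does not depend on $x$.
\item[(F3)] The measure $\cN(\cdot)=\int_\T\langle e_0,1_{(\cdot)}(H_x)e_0\rangle\,dx$ is, for every $x$, the weak limit of the normalized eigenvalue counting measures of the restrictions of $H_x$ to long intervals.
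\end{enumerate}

\subsection{Diophantine rotations}
Fix an integer $b\geqslant2$, depending on $\alpha$, such that for all large $m$:
\begin{enumerate}
\item[(D1)] $\|j\alpha\|_\T\geqslant m^{-b}$ for $0<|j|\leqslant m$;
\item[(D2)] if $j$ runs over the integers of an interval of length $m$, then $j\alpha$ visits every arc of length $m^{-1/b}$.
\end{enumerate}

\subsection{Elimination of sites}
Here the potential is an arbitrary complex sequence $v$. For integers $i<j$, let $H_{ij}$ be the restriction of $H$ to the sites of the open interval $(i,j)$, and put
$$
D_{ij}=\det(E-H_{ij}),\qquad G_{ij}=(E-H_{ij})^{-1},\qquad\tau_{ij}=\e^{j-i}/D_{ij}.
$$
By Cramer's rule, a solution of $H\psi=E\psi$ satisfies
\begin{equation}\label{poisson}
\psi(k)=\frac{\e^{k-i}D_{kj}\,\psi(i)+\e^{j-k}D_{ik}\,\psi(j)}{D_{ij}},\qquad i<k<j .
\end{equation}

Let $i<k<j$ and $D_{ik}D_{kj}\neq0$. The \emph{tent} at $k$ is the vector $u$ supported in $(i,j)$ with $u(k)=1$ and $(E-H_{ij})u=Fe_k$ for some number $F$. Explicitly,
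$$
F=E-v(k)-\e^2G_{ik}(k-1,k-1)-\e^2G_{kj}(k+1,k+1).
$$
Moreover
\begin{equation}\label{tent}
\e u(i+1)=\tau_{ik},\quad\e u(j-1)=\tau_{kj},\quad
\partial_EF=\sum_lu(l)^2,\quad\frac{\partial F}{\partial v(l)}=-u(l)^2 .
\end{equation}

Now let $i=k_0<k_1<\dots<k_{p+1}=j$, and suppose that the \emph{gaps} $(k_l,k_{l+1})$ have non-zero determinants. Let $\mathbf U$ be the matrix whose columns are the tents at $k_1,\dots,k_p$, each taken between its two neighbours. Let $\bF$ be the symmetric tridiagonal $p\times p$ matrix with the corresponding numbers $F$ on the diagonal and $-\tau_{k_lk_{l+1}}$ next to it. Then $(E-H_{ij})\mathbf U\zeta=\sum_l(\bF\zeta)_le_{k_l}$ for $\zeta\in\C^p$, so $\bF$ is the Schur complement of the gaps. If it is invertible, then $\bF^{-1}$ is a submatrix of $G_{ij}$, and
\begin{equation}\label{schur}
G_{ij}=\bigoplus_lG_{k_lk_{l+1}}+\mathbf U\bF^{-1}\mathbf U^T,\qquad
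\tau_{ij}=\frac{\prod_l\tau_{k_lk_{l+1}}}{\det\bF}.
\end{equation}
If all $\|G_{k_lk_{l+1}}\|\leqslant1/\eta$ with $\eta\leqslant1$, then $\|\mathbf U\|\leqslant3/\eta$. If in addition $v$ and $E$ are real, then by Cauchy interlacing $H_{ij}$ has at most $p$ eigenvalues in $(E-\eta,E+\eta)$. The case $p=1$ of \eqref{schur} gives, for $i<k<j$,
\begin{equation}\label{cut}
\e^2G_{ij}(i+1,i+1)-\e^2G_{ik}(i+1,i+1)=\tau_{ik}^2\,G_{ij}(k,k),
\end{equation}
and the analogous identity holds at the right end.

\begin{Definition}
The interval $(i,j)$ is \emph{$(\eta,\nu)$-good} if $\|G_{ij}\|\leqslant1/\eta$ and $|\tau_{ij}|\leqslant\e^{\nu(j-i)}$.
\end{Definition}

\begin{Lemma}\label{stab}
Suppose that $\|G_{ij}\|\leqslant1/\eta$, and change $E-v$ by at most $\omega\leqslant\eta/2$ at each site. Then the new resolvent has norm at most $2/\eta$, and $\log\tau_{ij}$ changes by at most $2(j-i)\omega/\eta$.
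\end{Lemma}
\begin{proof}
The matrix $E-H_{ij}$ is multiplied by $1+K$ with $\|K\|\leqslant\omega/\eta$.
\end{proof}

\subsection{Trigonometric approximation}
Let $\cG(M,\delta)$ be the set of real smooth functions with $\sup|g^{(l)}|\leqslant M\delta^{-l}(l!)^2$ for all $l\geqslant0$. Cut-off functions whose transition region has length $\delta$ can be chosen in $\cG(1,c\delta)$. The product of functions from $\cG(M,\delta)$ and $\cG(M',\delta)$ lies in $\cG(MM',\delta/2)$. A function $g\in\cG(M,\delta)$ on $\T$ has Fourier coefficients bounded by $CMe^{-c\sqrt{\delta|k|}}$. Hence, for small $\delta$ and $D\geqslant\delta^{-2}$, its Fourier truncation $g_D$ of degree $D$ satisfies
\begin{equation}\label{trunc}
\|g-g_D\|_{C^1}\leqslant Me^{-(\delta D)^{1/3}}.
\end{equation}

Finally, by the two-constants theorem there is an absolute constant $\vartheta\in(0,\frac12)$ such that every holomorphic function $g$ on $\{|z|<2\}$ with $|g|\leqslant1$ satisfies
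\begin{equation}\label{twoc}
\sup_{|z|\leqslant1}|g|\leqslant\Big(\sup_{[-1/2,1/2]}|g|\Big)^{2\vartheta}.
\end{equation}

\section{Construction of persistent resonances}
Throughout, $f(x)=\cos4\pi x$, $B=10b^2$, and $\lambda_0$ is large depending on $\alpha$. Put
$$
Z_0=(\log\lambda_0)^{1/3},\qquad Z_{n+1}=e^{Z_n^2},\qquad
\e_n=\lambda_n^{-1}=e^{-Z_n^3}=Z_{n+1}^{-Z_n},
$$
$$
\delta_n=Z_n^{-11B},\qquad\nu_0=1-Z_0^{-1/2},\qquad\nu_{n+1}=\nu_n-2/Z_{n+1}.
$$
When $n$ is fixed we abbreviate
$$
Z=Z_{n+1},\quad Z'=Z_{n+2},\quad r=Z^{-B},\quad\eta=r/Z,\quad\rho=r^{10},\quad\delta=\delta_{n+1}=r^{11}.
$$
Note that $\e_n$ is smaller than any fixed power of $1/Z$, and that $\exp(Z^{3/2})$ is smaller than any fixed positive power of $Z'$. All $O(\cdot)$ terms are uniform in $n$.

\subsection{The inductive hypothesis}
We write energies as $E=f(\xi)$ with $0<\xi<\frac14$. Different couplings will use disjoint ranges of $\xi$:
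$$
\Omega_0=\Big[\frac3{Z_0},\frac14-\frac1{Z_0}\Big],\qquad
\Omega_k=\Big[\frac{1+4^{-k}}{Z_0},\frac{1+2\cdot4^{-k}}{Z_0}\Big]\quad(k\geqslant1).
$$
\emph{For $\xi\in\Omega_k$ the hopping is always $\e=\e_k$.} The neighbourhoods $\Omega_k^+$ of $\Omega_k$ of radius $4^{-k-1}/Z_0$ are disjoint. Hence so are the sets $O_k=\pm\Omega_k^++\{0,\frac12\}\subset\T$.

By (D2), choose $N_k\in[Z_{k+1},2Z_{k+1}]$ with $\|N_k\alpha-\frac12\|_\T\leqslant Z_{k+1}^{-1/b}$, and put
$$
Y_k=\pm\Omega_k+\{0,N_k\alpha\}\subset O_k .
$$
Let $\chi_k$ be a cut-off function which equals $1$ on $\pm\Omega_k+N_k\alpha$ and is supported in $\pm\Omega_k^++\frac12$. Define
\begin{equation}\label{V0}
V_0=f+\sum_{k\geqslant0}\chi_k\cdot\big(f(\cdot-N_k\alpha)-f\big).
\end{equation}
Since $f$ has period $\frac12$, we can arrange that the $k$-th term lies in $\cG(Z_{k+1}^{-1/(2b)},Z_k^{-2})$. For $\xi\in\Omega_k$ we have $V_0=f(\xi)$ at the four points $\pm\xi$, $\pm\xi+N_k\alpha$.

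We consider potentials of the form
\begin{equation}\label{form}
V_n=V_0+\sum_{m=1}^nW_m,\qquad W_m\in\cG(\e_{m-1}^{\vartheta/2},\delta_m^2),\qquad
\operatorname{supp}W_m\subset\bigcup_{k<m}O_k .
\end{equation}
They satisfy $\|V_n-f\|_{C^1}\leqslant Z_0^{-3}$.

\begin{Definition}
A potential \eqref{form} is \emph{$n$-admissible} if there is a set $\Xi_n\subset\Omega_0\cup\dots\cup\Omega_n$, a union of at most $Z$ disjoint closed intervals, with the following properties.

\smallskip\noindent
\textup{(P1) Labels.} For $\sigma=\pm1$ there are $\kappa^\sigma\in\T$ and integers $N^\sigma\in[Z,2Z]$, constant on each component of $\Xi_n$. Put
$$
x^\sigma(\xi)=\kappa^\sigma+\sigma\xi,\qquad
X_n(\xi)=\{x^\sigma(\xi),\ x^\sigma(\xi)+N^\sigma\alpha:\ \sigma=\pm1\}.
$$
These four points are called the \emph{labels} of $\xi$. They are distinct, they lie in $Y_k$ if $\xi\in\Omega_k$, and different $\xi$ have no label in common.

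\smallskip\noindent
\textup{(P2) Approximate eigenvectors.} For each label $y$ of $\xi\in\Xi_n\cap\Omega_k$ there is a real unit vector $\psi_y$ supported in $[-\sqrt Z,\sqrt Z]$ with
$$
\|(H_y-f(\xi))\psi_y\|\leqslant2\e_n,\qquad\|\psi_y\|_\infty\leqslant0.9^{\,n-k}.
$$

\noindent
\textup{(P3) Independence.} Let $x\in\T$, and let $(\zeta_j)$ be a finitely supported real sequence which vanishes unless $x+j\alpha$ is a label. Then
$$
\sum_{l:\ x+l\alpha\in Y_0\cup\dots\cup Y_n}\Big|\sum_j\zeta_j\,\psi_{x+j\alpha}(l-j)^2\Big|\geqslant10^{-n}\sum_j|\zeta_j| .
$$

\noindent
\textup{(P4) Non-resonance.} For each $\xi\in\Xi_n$ and $x\in\T$ there are two subsets of $\Z$, whose elements are called \emph{left ends} and \emph{right ends}. Each of them meets every interval of length $\sqrt Z$ and contains all $j$ with $\dist(x+j\alpha,X_n(\xi))\leqslant1/Z$. Let $i$ be a left end and $j\geqslant i+\sqrt Z$ a right end, let $\delta\leqslant d\leqslant1$, and suppose that
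$$
\dist(x+l\alpha,X_n(\xi))\geqslant d\qquad\text{for all } i<l<j .
$$
Then $(i,j)$ is $(d/Z,\nu_n)$-good for $H_x$ at the energy $f(\xi)$.
\end{Definition}

The range $\Omega_n$ enters the construction at stage $n$, through the next lemma.

\begin{Lemma}[First step]\label{first}
Let $V_n$ be of the form \eqref{form}. For $\xi\in\Omega_n$, properties \textup{(P1)}, \textup{(P2)} and \textup{(P4)} hold with $\kappa^\sigma=0$, $N^\sigma=N_n$ and $\psi_y=e_0$. In particular, $V_0$ is $0$-admissible with $\Xi_0=\Omega_0$.
\end{Lemma}
\begin{proof}
We have $V_n=V_0$ on $O_n$, so $V_n=f(\xi)$ at the four labels. The hopping is $\e_n$. This gives (P1) and (P2).

Within distance $1/(4Z_0)$ of a label we have $|V_n'|\geqslant1/Z_0$. Elsewhere $|V_n-f(\xi)|\geqslant cZ_0^{-2}$. Hence
$$
|V_n(y)-f(\xi)|\geqslant Z_0^{-3}\dist(y,X_n(\xi)).
$$
Declare every integer to be both a left and a right end. In the situation of (P4), the diagonal entries of $E-H_{ij}$ are at least $2d/Z$ in modulus, and $2\e_n\leqslant d/Z$. So $\|G_{ij}\|\leqslant Z/d$ and $|\tau_{ij}|\leqslant(\e_nZ/d)^{j-i}$. Since $Z/d\leqslant Z^{12B}=\e_n^{-12B/Z_n}$, we get (P4). For $n=0$, (P3) is an equality.
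\end{proof}

\begin{Proposition}[Induction step]\label{step}
If $V_n$ is $n$-admissible, then there is $W_{n+1}$ such that $V_{n+1}=V_n+W_{n+1}$ is $(n+1)$-admissible, with
$$
\Xi_{n+1}=\Xi^*\cup\Omega_{n+1},\qquad\Xi^*\subset\Xi_n,\qquad|\Xi_n\setminus\Xi^*|\leqslant2/Z .
$$
\end{Proposition}

The proof occupies the next four subsections.

\subsection{Towers and cells}
We first remove the resonances between rising and falling branches. Let
$$
\Xi_n'=\{\xi\in\Xi_n:\ \|x^+(\xi)-x^-(\xi)-j\alpha\|_\T\geqslant2r\ \text{ for }|j|\leqslant10Z^3\}.
$$
On each component of $\Xi_n$ we have $x^+-x^-=2\xi+\mathrm{const}$. Hence $\Xi_n'$ has at most $Z^5$ components and $|\Xi_n\setminus\Xi_n'|\leqslant1/Z$.

\begin{Lemma}\label{pairs}
Let $\xi\in\Xi_n'$, $p,p'\in X_n(\xi)$ and $|j|\leqslant5Z^3$. If $\|p+j\alpha-p'\|_\T<2r$, then $p,p'$ belong to the same sign $\sigma$ and $p+j\alpha=p'$. Consequently, if $0<d\leqslant r$, the visits of any orbit to the open $d$-neighbourhood of $X_n(\xi)$ come in pairs $\{j,j+N^\sigma\}$, and different pairs are more than $4Z^3$ apart.
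\end{Lemma}
\begin{proof}
Opposite signs are excluded by the definition of $\Xi_n'$. For equal signs, $p+j\alpha-p'=j'\alpha$ with $|j'|\leqslant6Z^3$, and (D1) forces $j'=0$.
\end{proof}

Fix an arc of length $Z^{-6b}$. Its first return time is constant on each of at most three subarcs. By (D1) and (D2), it lies between $Z^5$ and $1/r$. Cut these subarcs into intervals $J$ of length $\rho$, discarding the remainders. We obtain \emph{towers} $\{J+j\alpha:0\leqslant j<h\}$ of heights $Z^5\leqslant h\leqslant1/r$. Their \emph{levels} $J+j\alpha$ have disjoint interiors and cover $\T$ up to measure $3\rho/r$.

A level $I=J+j\alpha$ is a \emph{cell of sign $\sigma$} if $3Z^3\leqslant j\leqslant h-3Z^3$ and $I=x^\sigma(\Theta)$ for some interval $\Theta\subset\Xi_n'$. Its \emph{partner} $I+N^\sigma\alpha$ is a level of the same tower. By (P1), all cells and partners are distinct levels.

Let $\Xi^*\subset\Xi_n'$ be the set of $\xi$ such that, for both signs $\sigma$, the point $x^\sigma(\xi)$ lies in a cell of sign $\sigma$, at distance at least $3\delta$ from its endpoints. The maps $x^\sigma$ are injective and preserve length. A point of $\Xi_n'$ can be lost for four reasons: its label is in no tower, is near the top or bottom of a tower, or is near the endpoint of a level, or the point itself is within $\rho$ of $\partial\Xi_n'$. Therefore
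$$
|\Xi_n'\setminus\Xi^*|\leqslant C\big(\rho/r+Z^{-2}+\delta/\rho+\rho Z^5\big)\leqslant1/Z .
$$
The set $\Xi^*$ has at most $2/\rho$ components, and each of them corresponds to one cell of each sign.

\subsection{The two-state problem}
By \eqref{trunc}, there is a real trigonometric polynomial $T$ of degree at most $Z^{20}$ with
\begin{equation}\label{T}
\|V_n-T\|_{C^1}\leqslant e^{-Z^4}.
\end{equation}
Indeed, the terms of \eqref{V0} with $k\geqslant n+2$ are much smaller than $e^{-Z^4}$ in $C^1$, and the sum of all other terms of $V_n-f$ lies in $\cG(1,Z^{-2})$. The derivative $T'$ is bounded by $C$ on the strip $|\operatorname{Im}y|\leqslant Z^{-20}$.

Fix a tower, and let $y_*$ be the centre of its base. For $z\in\C$ and $w\in\C^h$ consider the potential
\begin{equation}\label{v}
v(j)=T(y_*+z+j\alpha)+w_j,\qquad0\leqslant j<h .
\end{equation}
Fix a cell $I=x^\sigma(\Theta)$ of this tower, and renumber the sites so that $I$ corresponds to the site $0$. Let $y_0$ and $\xi_0$ be the centres of $I$ and $\Theta$. Put $E_0=f(\xi_0)$, $\kappa=\kappa^\sigma$ and $N=N^\sigma$. For $y\in I$, the labels $y$ and $y+N\alpha$ both have energy $f(y-\kappa)$.

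Apply (P4) to $\xi_0$ and $y_0$, and choose a left end $m_-\in[-2Z^3,-Z^3]$ and a right end $m_+\in N+[Z^3,2Z^3]$. By Lemma \ref{pairs}, (P4) with $d=2r$, and \eqref{T}, the three \emph{reference intervals}
$$
(m_-,0),\qquad(0,N),\qquad(N,m_+)
$$
are $(\eta,0.9)$-good at $(E,z,w)=(E_0,0,0)$. Let $u_1,u_2$ be the tents at $0$ and $N$, let $F_1,F_2$ be the corresponding diagonal entries, and let $\tau=\tau_{0N}$. The Schur complement of $(m_-,m_+)$ is
\begin{equation}\label{block}
\begin{pmatrix}F_1&-\tau\\-\tau&F_2\end{pmatrix}.
\end{equation}
Let $U_l\in[1,9\eta^{-2}]$ be the value of $\|u_l\|^2$ at $(E_0,0,0)$, and put
$$
\cD=\{|E-E_0|\leqslant Z\rho,\ |z|\leqslant2\rho,\ \|w\|_\infty\leqslant\rho\}.
$$

\begin{Lemma}\label{local}
There are holomorphic functions $a_1(z,w)$, $a_2(z,w)$, $Q(E,z,w)$, real for real arguments, and a number $Q_0>0$, such that on $\cD$:
\begin{enumerate}
\item[(i)] $F_l=(E-a_l)\,U_l\,(1+O(r^6))$ for $l=1,2$;
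\item[(ii)] for every $y\in I$, in $\ell^2$,
$$
U_1^{-1/2}u_1=\pm\psi_y+O(r^6),\qquad U_2^{-1/2}u_2=\pm\psi_{y+N\alpha}(\cdot-N)+O(r^6);
$$
\item[(iii)] $F_1F_2=\tau^2$ if and only if $(E-a_1)(E-a_2)=Q$, and
$$
Q=\frac{\tau^2}{U_1U_2}(1+O(r^6))=Q_0(1+O(r^6)),\qquad e^{-Z^{3/2}}\leqslant\sqrt{Q_0}\leqslant\e^{Z/2};
$$
\item[(iv)] $|a_l(z,0)-f(y_0+z-\kappa)|\leqslant\e_n^\vartheta$ for $|z|\leqslant\rho$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By Lemma \ref{stab}, the reference intervals remain $(\eta/2,1/2)$-good when $|E-E_0|$, $|z|$ and $\|w\|_\infty$ are at most $c\eta$. There $\|u_l\|\leqslant C/\eta$. By Cauchy's estimate, on $\cD$ the vector $u_l$ differs from its value at $(E_0,0,0)$ by $O(Z\rho/\eta^2)=O(r^7)$. By Lemma \ref{stab}, $\tau$ varies on $\cD$ by a factor $1+O(r^7)$. By \eqref{tent}, $\partial_EF_l=U_l(1+O(r^7))$, and the derivatives of $F_l$ in $z$ and $w$ are $O(U_l)$.

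Let $y\in I$, $z=y-y_0$ and $w=0$. By (P2) and \eqref{T}, the matrix $H_{m_-N}$ has an eigenvalue within $3\e_n$ of $f(y-\kappa)$. By interlacing, it has no other eigenvalue within $\eta/2$ of $E_0$. This eigenvalue is a zero of $F_1$, with eigenvector $u_1$. Hence at this energy $\psi_y=\pm u_1/\|u_1\|+O(\e_n/\eta)$, which gives (ii) for $u_1$.

Taking $y=y_0$ and using the bounds on the derivatives, we find $|F_1(E_0,z,w)|\leqslant C\rho U_1$ on $\cD$. By Rouch\'e's theorem, $F_1$ has exactly one zero $E=a_1(z,w)$ in $\cD$, and $|a_1-E_0|\leqslant C\rho$. Integrating $\partial_EF_1$ gives (i). The difference in (iv) is at most $1$ for $|z|<2\rho$, and at most $3\e_n$ on $[-\rho/2,\rho/2]$. So (iv) follows from \eqref{twoc}. The case $l=2$ is the same.

For (iii), put $Q=\tau^2(E-a_1)(E-a_2)/(F_1F_2)$, and let $Q_0$ be the value of $\tau^2/(U_1U_2)$ at $(E_0,0,0)$. At that point $|D_{0N}|\leqslant4^N$, so $(\e/4)^{2Z}\leqslant|\tau|\leqslant\e^{Z/2}$. The bounds on $Q_0$ follow, because $\log(1/\e)\leqslant Z_n^3=(\log Z)^{3/2}$.
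\end{proof}

\subsection{Prescribing the eigenvalues}
For each cell we now choose a splitting $t$. Put $t_0=(4Q_0/3)^{1/2}/|f'(\xi_0)|$. Then $Z'^{-1/b}\leqslant r^6t_0$. So by (D2) there are an integer $N'\in[Z',2Z']$ and a number $t$ with
\begin{equation}\label{t}
t=t_0(1+O(r^6)),\qquad2t\equiv(N-N')\alpha\pmod1 .
\end{equation}
Note that $t\leqslant\e_n$. The target eigenvalues are
$$
E_1(z)=f(y_0+z-\kappa-t),\qquad E_2(z)=f(y_0+z-\kappa+t).
$$
Write $E_1=\bar E+s$ and $E_2=\bar E-s$. Then $s=\sin4\pi(y_0+z-\kappa)\,\sin4\pi t$, and $y_0-\kappa=\sigma\xi_0$. Hence
\begin{equation}\label{s}
s^2=\tfrac43Q_0(1+O(r^6)),\qquad|z|\leqslant2\rho .
\end{equation}

If $a_l=\bar E+s\theta_l$, then by Lemma \ref{local}(iii) both $E_1$ and $E_2$ are eigenvalues of $H_{m_-m_+}$ exactly when
\begin{equation}\label{theta}
(1-\theta_1)(1-\theta_2)=\frac{Q(E_1,z,w)}{s^2},\qquad(1+\theta_1)(1+\theta_2)=\frac{Q(E_2,z,w)}{s^2}.
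\end{equation}
Both right-hand sides equal $\frac34+O(r^6)$. With right-hand sides equal to $\frac34$, the point $(\frac12,-\frac12)$ is a non-degenerate solution. So \eqref{theta} has a holomorphic solution
$$
\theta_1(z,w)=\tfrac12+O(r^6),\qquad\theta_2(z,w)=-\tfrac12+O(r^6),
$$
which is real for real arguments.

\begin{Lemma}\label{tune}
For each tower there is a holomorphic map $z\mapsto w(z)\in\C^h$ on $\{|z|<\rho\}$, real for real $z$, with $\|w(z)\|_\infty\leqslant\e_n^{\vartheta/2}$, such that
$$
a_l(z,w(z))=\bar E(z)+s(z)\,\theta_l(z,w(z)),\qquad l=1,2,
$$
for all cells of the tower simultaneously. Moreover $w_j=0$ unless $y_*+j\alpha\in Y_0\cup\dots\cup Y_n$.
\end{Lemma}
\begin{proof}
Let $\Phi(z,w)$ be the vector with components $a_l-\bar E-s\theta_l$. We index them by the sites $j$ of the cells and their partners. We only use the coordinates $w_i$ with $y_*+i\alpha\in Y_0\cup\dots\cup Y_n$, and we give both spaces the $\ell^\infty$ norm. By Lemma \ref{local}(iv) and $t\leqslant\e_n$,
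$$
\|\Phi(z,0)\|\leqslant2\e_n^\vartheta,\qquad|z|<\rho .
$$

By \eqref{tent}, $\partial a_l/\partial w_i=u_l(i)^2/\sum_{i'}u_l(i')^2$, evaluated at $E=a_l$. By Cauchy's estimate, the derivative of $s\theta_l$ in $w$ is $O(\e_n/\rho)$ for $\|w\|_\infty\leqslant\rho/2$. So Lemma \ref{local}(ii) gives, for such $w$,
$$
\|\partial_w\Phi-\mathcal J\|\leqslant Cr^6,\qquad\mathcal J_{ji}=\psi_{y_*+j\alpha}(i-j)^2 .
$$
Property (P3) says that $\|\mathcal J^T\zeta\|_1\geqslant10^{-n}\|\zeta\|_1$. By duality, each basis vector has a real preimage under $\mathcal J$ of norm at most $10^n$. Thus $\mathcal J$ has a real linear right inverse $R$ with $\|R\|\leqslant10^nh\leqslant r^{-2}$.

The map $\zeta\mapsto\zeta-\Phi(z,R\zeta)$ is therefore a contraction of the ball $\|\zeta\|\leqslant4\e_n^\vartheta$ into itself, with constant $O(r^4)$. Its fixed point $\zeta(z)$ is holomorphic, and real for real $z$. Take $w=R\zeta$.
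\end{proof}

Let $\chi$ be a cut-off function supported in $(-\rho/2,\rho/2)$ and equal to $1$ for $|z|\leqslant\rho/2-\delta$. On each tower define
$$
W_{n+1}(y_*+z+j\alpha)=\chi(z)\,w_j(z),\qquad|z|\leqslant\rho/2,\quad0\leqslant j<h,
$$
and put $W_{n+1}=0$ elsewhere. By Cauchy's estimates, $W_{n+1}\in\cG(\e_n^{\vartheta/2},\delta^2)$. It is supported in the $\rho$-neighbourhood of $Y_0\cup\dots\cup Y_n$, hence in $O_0\cup\dots\cup O_n$. So $V_{n+1}$ has the form \eqref{form}.

We call \eqref{v} with $w=w(z)$ the \emph{tuned potential}. If $y=y_0+z$ lies in a cell, at distance at least $\delta$ from its endpoints, then the tuned potential differs from $V_{n+1}(y+j\alpha)$ by at most $e^{-Z^4}$ on $(m_-,m_+)$.

\subsection{Proof of Proposition \ref{step}}
Lemma \ref{first}, applied at stage $n+1$, gives (P1), (P2) and (P4) on $\Omega_{n+1}$. We verify these properties on $\Xi^*$, and (P3) on all of $\Xi_{n+1}$.

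\medskip\noindent\textbf{Labels.}
Let $\xi\in\Xi^*$ and $\sigma=\pm1$, and let $N,N',t$ belong to the cell containing $x^\sigma(\xi)$. The new labels of sign $\sigma$ are
\begin{equation}\label{new}
x^\sigma(\xi)+t\qquad\text{and}\qquad x^\sigma(\xi)-t+N\alpha .
\end{equation}
By \eqref{t}, the second equals the first plus $N'\alpha$. They lie in the cell and in its partner, respectively. So they are also old labels, and (P1) holds.

\medskip\noindent\textbf{Approximate eigenvectors.}
Let $y=y_0+z$ be a real point of a cell, and take the tuned potential. Then $E_1(z)$ and $E_2(z)$ are distinct eigenvalues of $H_{m_-m_+}$. By \eqref{block}, their eigenvectors are $u_1+(\tau/F_2)u_2$ and $u_2+(\tau/F_1)u_1$, respectively. At $E=E_1$, Lemma \ref{local} and \eqref{s} give
$$
\frac{\tau^2U_2}{F_2^2U_1}=\frac{Q}{s^2(1-\theta_2)^2}(1+O(r^6))=\frac13+O(r^6).
$$
In the same way $\tau^2U_1/(F_1^2U_2)=\frac13+O(r^6)$ at $E=E_2$. Write $\phi_1=\psi_y$ and $\phi_2=\psi_{y+N\alpha}(\cdot-N)$. These vectors have disjoint supports. By Lemma \ref{local}(ii), the normalized eigenvectors are
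\begin{equation}\label{mix}
\pm\tfrac{\sqrt3}2\phi_1\pm\tfrac12\phi_2+O(r^6)\qquad\text{and}\qquad\pm\tfrac12\phi_1\pm\tfrac{\sqrt3}2\phi_2+O(r^6).
\end{equation}

At $y=x^\sigma(\xi)+t$ we have $E_1=f(\xi)$, and we assign the first eigenvector to the first label in \eqref{new}. At $y=x^\sigma(\xi)-t$ we have $E_2=f(\xi)$, and we assign the second eigenvector, shifted by $N$, to the second label. Denote these vectors by $\psi'$. They are supported in $[-3Z^3,3Z^3]$. By \eqref{tent}, extending them by zero creates an error of at most $2\e^{Z^3/2}$. Passing from the tuned potential to $V_{n+1}$ costs $e^{-Z^4}$. The total is less than $\e_{n+1}$. Since $\sqrt3/2<0.9$ and $r^6$ is much smaller than $0.9^n$, \eqref{mix} also gives the bound on the sup norm. This proves (P2).

\medskip\noindent\textbf{Independence.}
Fix $x$. If $x+j\alpha$ lies in a cell or a partner, let $j^*=j\pm N$ be the corresponding site of the partner or cell. The map $j\mapsto j^*$ is an involution. Let $P_j=\psi_{x+j\alpha}(\cdot-j)^2$, and define $P_j'$ in the same way from $\psi'$. By \eqref{mix},
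$$
P_j'=\tfrac34P_j+\tfrac14P_{j^*}+O(r^6)\quad\text{in }\ell^1 .
$$
Let $\zeta$ be supported on the new labels that come from $\Xi^*$. The sequence $\frac34\zeta_j+\frac14\zeta_{j^*}$ is supported on old labels, and its $\ell^1$ norm is at least $\frac12\|\zeta\|_1$. By (P3), the $\ell^1$ norm of $\sum\zeta_jP_j'$ over the sites in $Y_0\cup\dots\cup Y_n$ is at least
$$
\big(\tfrac12 10^{-n}-Cr^6\big)\|\zeta\|_1\geqslant\tfrac13 10^{-n}\|\zeta\|_1 .
$$
Now add coefficients $\tilde\zeta$ on the labels of $\Omega_{n+1}$, whose vectors are basis vectors at sites in $Y_{n+1}$. Let $M$ be the left-hand side of (P3) at stage $n+1$. The added terms do not affect the sites in $Y_0\cup\dots\cup Y_n$, so $M\geqslant\frac1310^{-n}\|\zeta\|_1$. The sites in $Y_{n+1}$ give $M\geqslant\|\tilde\zeta\|_1-\|\zeta\|_1$. Hence $\|\zeta\|_1+\|\tilde\zeta\|_1\leqslant(1+6\cdot10^n)M$, which proves (P3).

\medskip\noindent\textbf{Non-resonance.}
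Fix $\xi\in\Xi^*$ and $x\in\T$, put $E=f(\xi)$, and let
$$
S=\{j:\ \dist(x+j\alpha,X_n(\xi))<\delta\}.
$$
By Lemma \ref{pairs}, $S$ consists of pairs $\{j,j+N^\sigma\}$ which are more than $4Z^3$ apart. By (P4) at stage $n$ and Lemma \ref{stab}, all gaps between consecutive sites of $S$ are $(\delta^2,\nu_n-1/Z)$-good for $V_{n+1}$.

Call $j$ \emph{close} if $\dist(x+j\alpha,X_{n+1}(\xi))\leqslant1/Z'$. Close sites belong to $S$. The new right ends are the first elements of the pairs and the close sites. The new left ends are the second elements of the pairs and the close sites. By (D2), both sets meet every interval of length $\sqrt{Z'}$.

Let $(i,j)$ and $d\in[\delta_{n+2},1]$ be as in (P4) at stage $n+1$. Let $\bF$ be the Schur complement on the sites of $S\cap(i,j)$. These sites form \emph{blocks}: complete pairs, and at most two single sites. A single site occurs only when the other element of its pair is $i$ or $j$ and is close.

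The entries of $\bF$ joining different blocks are at most $\e^{Z^3/2}\leqslant\e_{n+1}$. Consider a pair, and let $y=y_0+z$ be the phase at its first site. It lies within $\delta$ of $x^\sigma(\xi)$, hence in a cell, at distance at least $2\delta$ from the endpoints. The two gaps adjacent to the pair, and the two outer reference intervals, are good and have length at least $Z^3$. So \eqref{cut} shows that the corresponding entries of $\bF$ agree with those of \eqref{block}, for the tuned potential, up to $C\e_{n+1}$. We now estimate the tuned blocks.

\emph{Complete pairs.} The inverse of \eqref{block} is a submatrix of $G_{m_-m_+}$. By interlacing, $E_1(z)$ and $E_2(z)$ are the only eigenvalues of $H_{m_-m_+}$ within $\eta/2$ of $E_0$. Both sites of the pair are at distance at least $d$ from the labels \eqref{new}. This means that $\|y-x^\sigma(\xi)\mp t\|_\T\geqslant d$. Since $|f'|\geqslant1/Z_0$ near $\pm\xi$, we get $|E-E_l(z)|\geqslant d/Z_0$ for $l=1,2$. So the inverse of the block has norm at most $\max(Z_0/d,4/\eta)$.

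\emph{Single sites.} Suppose that the first site of the pair is close, and the second is the single site. Then $E=E_1(z)+O(1/Z')$, while $E_1-a_2=s(1-\theta_2)$ has modulus about $\frac32|s|$. By \eqref{s} and Lemma \ref{local}, $|s|\geqslant e^{-Z^{3/2}}$, which is much larger than $1/Z'$. Hence $|F_2|\geqslant|s|/2$. In the opposite case, $E_2-a_1=-s(1+\theta_1)$ gives $|F_1|\geqslant|s|/2$.

Thus every tuned block has an inverse of norm at most $Z'^{1/4}/d$. The errors are $O(\e_{n+1})=O(Z'^{-Z})$, so
$$
\|\bF^{-1}\|\leqslant2Z'^{1/4}/d\leqslant Z'^{12B}=e^{12BZ^2}.
$$
By \eqref{schur},
$$
\|G_{ij}\|\leqslant\delta^{-2}+18\,\delta^{-4}Z'^{1/4}/d\leqslant Z'/d .
$$
The matrix $\bF$ has size at most $(j-i)/Z^3$. Hence
$$
|\det\bF|\geqslant e^{-12B(j-i)/Z}\geqslant\e^{(j-i)/Z}.
$$
The second formula in \eqref{schur} now gives $|\tau_{ij}|\leqslant\e^{(\nu_n-2/Z)(j-i)}$. This proves (P4) and completes the proof of Proposition \ref{step}. \qed

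\subsection{The limit potential}
Start from $V_0$ and apply Proposition \ref{step} repeatedly. Put
$$
\nu=1-2Z_0^{-1/2},\qquad\Xi^{(k)}=\bigcap_{n\geqslant k}(\Xi_n\cap\Omega_k)=\bigcap_{n\geqslant k}(\Xi_n'\cap\Omega_k).
$$

\begin{Theorem}\label{limit}
The potentials $V_n$ converge in $C^\infty(\T)$ to a function $V$, and $V\to f$ in $C^\infty(\T)$ as $\lambda_0\to\infty$. The sets $\Xi^{(k)}$ are compact, with $|\Xi^{(k)}|>0$ and $|\Xi^{(0)}|\geqslant\frac14-5/Z_0$. For the potential $V$ and every $n$, the vectors of \textup{(P2)} satisfy
\begin{equation}\label{quasi}
\|(H_y-f(\xi))\psi_y\|\leqslant\e_n^{\vartheta/3},
\end{equation}
and the intervals of \textup{(P4)} are $(d/(2Z),\nu)$-good.
\end{Theorem}
\begin{proof}
For each $l$ we have
$$
\|W_m\|_{C^l}\leqslant(l!)^2\,Z_m^{22Bl-\vartheta Z_{m-1}/2}.
$$
This is summable in $m$, and the sum tends to $0$ as $\lambda_0\to\infty$. The same is true for the terms of \eqref{V0}. The measure removed from $\Omega_k$ is at most $\sum_{n\geqslant k}2/Z_{n+1}\leqslant3/Z_{k+1}$, while $|\Omega_k|\geqslant4^{-k}/Z_0$. Finally, $\|V-V_n\|_\infty\leqslant2\e_n^{\vartheta/2}$, so the last two assertions follow from (P2), (P4) and Lemma \ref{stab}.
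\end{proof}

Put $\Sigma_k=\lambda_kf(\Xi^{(k)})$. This is a compact set of positive Lebesgue measure. By \eqref{quasi}, it is contained in the spectrum of $H_{\lambda_kV,\alpha,x}$, which does not depend on $x$. Theorem \ref{res} follows from \eqref{quasi} with $y=x^+(\xi)$ and $N=N^+$.

\section{Spectral applications}
In this section we prove Theorem \ref{main}. We fix $k$, use the potential $V$ with hopping $\e=\e_k$, and let $n\geqslant k$ tend to infinity.

\subsection{Lyapunov exponent and density of states}
Let $\xi\in\Xi^{(k)}$, $E=f(\xi)$, $x=x^+(\xi)$ and $N=N^+$, at stage $n$. By Lemma \ref{pairs} and Theorem \ref{limit}, the interval $(0,N)$ is $(\eta/2,\nu)$-good. One entry of $A_{N-1}(x)$ equals $D_{0N}/\e^{N-1}=\e/\tau_{0N}$. Hence
$$
\|A_{N-1}(x)\|\geqslant\lambda_k^{\nu N-1}.
$$
Since $N\to\infty$, (F1) gives $L(E)\geqslant\nu\log\lambda_k$. This is part (1) of Theorem \ref{main}.

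\begin{Proposition}\label{dos}
$\cN(f(\Xi^{(k)}))\geqslant4|\Xi^{(k)}|$.
\end{Proposition}
\begin{proof}
Cut $\Xi_n'\cap\Omega_k$ into at most $2/r$ intervals $\Theta$ of length at most $r/2$. Let $\Theta^-$ be $\Theta$ with a piece of length $\delta$ removed from each end.

An orbit visits the labels of the points of $\Theta^-$ with frequency $4|\Theta^-|$. By Lemma \ref{pairs}, these visits are at least $Z$ apart. So the corresponding translates of the vectors $\psi_y$ have disjoint supports, and so do their images under $H_x$. By \eqref{quasi}, the restriction of $H_x$ to a long interval has at least one eigenvalue in the $\e_n^{\vartheta/3}$-neighbourhood of $f(\Theta^-)$ for each such vector supported in it. The closure of this neighbourhood lies in the interior of $f(\Theta)$. By (F3), $\cN(\operatorname{int}f(\Theta))\geqslant4|\Theta^-|$.

Summing over $\Theta$, we get
$$
\cN(f(\Xi_n'\cap\Omega_k))\geqslant4|\Xi_n'\cap\Omega_k|-16\,\delta/r .
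$$
The sets $\Xi_n'\cap\Omega_k$ decrease to $\Xi^{(k)}$, and $f$ is injective on $(0,\frac14)$. Letting $n\to\infty$ finishes the proof.
\end{proof}

This proves part (3) of Theorem \ref{main}, and it gives $\cN_{\lambda_0V}(\Sigma_0)\geqslant1-20/Z_0$.

\subsection{Absence of eigenvalues}
\begin{Proposition}\label{noeig}
For every $x\in\T$, the operator $H_x$ has no eigenvalue in $f(\Xi^{(k)})$.
\end{Proposition}
\begin{proof}
Suppose that $H_x\psi=E\psi$ with $\|\psi\|=1$, $E=f(\xi)$ and $\xi\in\Xi^{(k)}$. We show that
\begin{equation}\label{sup}
\|\psi\|_\infty\leqslant0.9^{\,n-k}+Cr
\end{equation}
for all $n\geqslant k$, which is absurd. Call $j$ \emph{resonant} if $\dist(x+j\alpha,X_n(\xi))<r$. By Lemma \ref{pairs}, resonant sites are at least $Z$ apart.

First let $l$ be at distance at least $Z/10$ from all resonant sites. Choose a left end $i<l$ and a right end $j>l$, both at a distance between $Z/20$ and $Z/20+\sqrt Z$ from $l$. By Theorem \ref{limit}, $(i,j)$ is $(\eta/2,0.9)$-good, so $|D_{ij}|\geqslant\e^{Z/90}$. Also $|D_{il}|,|D_{lj}|\leqslant4^{Z/19}$. By \eqref{poisson},
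\begin{equation}\label{far}
|\psi(l)|\leqslant2\cdot4^{Z/19}\,\e^{Z/20-Z/90}\leqslant\e^{Z/30}.
\end{equation}

Now let $l$ be within $Z/10$ of a resonant site $l_0$. Choose a left end $i<l_0$ and a right end $j>l_0$, both at a distance between $Z/2$ and $Z/2+\sqrt Z$ from $l_0$. Then \eqref{far} applies at $i$ and at $j$. So the restriction $\tilde\psi$ of $\psi$ to $(i,j)$ satisfies
$$
\|(E-H_{ij})\tilde\psi\|\leqslant2\e^{Z/30}.
$$
The only resonant site in $(i,j)$ is $l_0$. If $\dist(x+l_0\alpha,X_n(\xi))\geqslant\delta$, then $\|G_{ij}\|\leqslant2Z/\delta$, and therefore $\|\tilde\psi\|\leqslant r$.

Otherwise $x+l_0\alpha$ is within $\delta$ of a label $p$ of $\xi$. Then $l_0$ is both a left and a right end, and the intervals $(i,l_0)$ and $(l_0,j)$ are $(\eta/2,\nu)$-good. By interlacing, $H_{ij}$ has at most one eigenvalue within $\eta/2$ of $E$. By \eqref{quasi}, the unit vector $\phi=\psi_p(\cdot-l_0)$ satisfies $\|(E-H_{ij})\phi\|\leqslant C\delta$. So this eigenvalue exists, and both $\phi$ and $\tilde\psi$ lie within $C\delta/\eta$ of its eigenline. Since $\|\tilde\psi\|\leqslant1$, we obtain
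$$
|\psi(l)|\leqslant\|\phi\|_\infty+C\delta/\eta\leqslant0.9^{\,n-k}+Cr .
$$
This proves \eqref{sup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (1) and (3), and the two limits as $\lambda_0\to\infty$, were proved above. Part (2) follows from Proposition \ref{noeig}, part (1) and (F2). Finally, the set of phases for which the spectral projection of $H_{\lambda_kV,\alpha,x}$ on $\Sigma_k$ is non-zero is invariant under $x\mapsto x+\alpha$. It has positive measure by part (3) and (F3), hence full measure. By part (2), the range of this projection lies in the singular continuous subspace.
\end{proof}

\end{document}
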